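\documentclass{amsart}
\usepackage{amssymb}

\title{Two-row Schur polynomials and the failure of the Fomin-Kirillov nonnegativity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\E{\mathcal{E}}
\def\S{\mathfrak{S}}
\def\t{\theta}
\def\la{\lambda}
\def\Fl{\mathit{Fl}}
\def\H{{\rm H}}

\begin{document}

\begin{abstract}
Fomin and Kirillov conjectured that every Schubert polynomial, evaluated at the Dunkl elements of their quadratic algebra $\E_n$, is a nonnegative combination of monomials in the generators. We disprove this conjecture and its quantum version: the element $s_{(5,5)}(\t_1,\t_2,\t_3,\t_4)$ of $\E_{10}$ has no such expansion. More generally, the conjecture fails for every two-row shape $(a,b)$ with $b\geq 5$, and for almost all partitions, once the ambient rectangle is large enough. The proof needs no computer calculation.

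In the positive direction, we extend the theorem of M\'esz\'aros, Panova and Postnikov from hooks and hooks plus a box to the shapes $(a,3)$ and their conjugates.
\end{abstract}

\maketitle

\section{Brief Introduction}

The structure constants $c_{uv}^w$ of the cohomology ring of the flag manifold $\Fl_n$ are nonnegative for geometric reasons, but no combinatorial rule for them is known in general. In 1999 Fomin and Kirillov \cite{FK} proposed a way to find one. They embedded the cohomology ring in a noncommutative algebra $\E_n$ whose generators act along the edges of the Bruhat order, and conjectured that each Schubert class is a nonnegative combination of monomials in these generators.

Postnikov \cite{P} proved the conjecture for Schur polynomials $s_\la$ whose shape is a row or a column. M\'esz\'aros, Panova and Postnikov \cite{MPP} proved it for hooks and for hooks with a box added at $(2,2)$, and proposed two-row shapes as the next case. Yu \cite{Yu} recently gave a positive rule for the constants $c_{uv}^w$ in the two-row case, using positroid varieties. That rule does not give an expansion in $\E_n$, and to our knowledge the conjecture itself has not been proved for any further Schur shapes in arbitrary rectangles since \cite{MPP}.

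The main result of this paper is that the conjecture is false, and that it fails for two-row shapes. Our tool is Lee's extended Bruhat action of $\E_n$ \cite{Lee}. We find a matrix entry of this action in which $s_{(a,5)}$ is positive, and show that each monomial contributing to this entry also contributes to an entry in which $s_{(a,5)}$ vanishes. We also prove the conjecture for the shapes $(a,3)$. Among two-row shapes, only $(a,4)$ is left undecided.

\medskip

Section \ref{sec:back} recalls the conjecture and states our results. Section \ref{sec:five} contains the counterexample, and Section \ref{sec:other} transfers it to other shapes. Section \ref{sec:three} proves the positive result.

\section{Background and definitions}
\label{sec:back}

\subsection{The Fomin-Kirillov nonnegativity conjecture}

The {\it Fomin-Kirillov algebra} $\E_n$ is the associative $\mathbb{C}$-algebra with generators $x_{ij}$, $1\leq i<j\leq n$, and relations
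\begin{gather*}
x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij}\quad\text{for distinct } i,j,k,l,\\
x_{ij}x_{jk}=x_{ik}x_{ij}+x_{jk}x_{ik},\qquad
x_{jk}x_{ij}=x_{ij}x_{ik}+x_{ik}x_{jk}\quad\text{for } i<j<k.
\end{gather*}
The {\it Dunkl elements} $\t_i=-\sum_{j<i}x_{ji}+\sum_{j>i}x_{ij}$ commute and generate a copy of $\H^*(\Fl_n)$ \cite{FK}. Let $\E_n^+$ be the cone of linear combinations of monomials in the $x_{ij}$, $i<j$, with nonnegative real coefficients. Write $\S_w$ for the Schubert polynomial of $w$.

\begin{conjecture}\label{c1}{\rm \cite[Conjecture 8.1]{FK}}
For every $w\in S_n$ we have $\S_w(\t_1,\dots,\t_n)\in\E_n^+$.
\end{conjecture}

Throughout, $n=k+l$, $I=\{1,\dots,k\}$ and $J=\{k+1,\dots,n\}$. For a symmetric function $g$ we write $g(\t)=g(\t_1,\dots,\t_k)$. If $\la$ fits in the $k\times l$ rectangle, then $s_\la(x_1,\dots,x_k)=\S_w$ for the Grassmannian permutation $w\in S_n$ with $w_i=\la_{k+1-i}+i$ for $i\leq k$ and $w_{k+1}<\dots<w_n$. We call $\la$ {\it $(k,l)$-nonnegative} if $s_\la(\t)\in\E_{k+l}^+$. The conjugate of $\la$ is denoted $\la'$.

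We rely on the Pieri formula in $\E_n$.

\begin{theorem}\label{th:pieri}{\rm \cite[Theorem 3.1]{P}, see also \cite[Section 2]{MPP}}
In $\E_n$ we have
$$h_d(\t)=\sum x_{i_1j_1}\cdots x_{i_dj_d},$$
summed over $i_1\leq\dots\leq i_d$ in $I$ and distinct $j_1,\dots,j_d$ in $J$. The same sum over distinct $i_1,\dots,i_d$ in $I$ and $j_1\leq\dots\leq j_d$ in $J$ equals $e_d(\t)$.
\end{theorem}

As noted in \cite{MPP}, the Jacobi-Trudi identities now show that $s_\la(\t)=0$ unless $\la$ fits in the $k\times l$ rectangle. Let $\la^{\rm r}$ and $\la^{\rm c}$ be obtained from $\la$ by deleting the first row and the first column, respectively. The Pieri rule for Schur functions then gives
\begin{equation}\label{peel}
s_\la(\t)=h_l(\t)\,s_{\la^{\rm r}}(\t)\ \text{ if }\la_1=l,\qquad
s_\la(\t)=e_k(\t)\,s_{\la^{\rm c}}(\t)\ \text{ if }\la'_1=k.
\end{equation}

\subsection{New results}

\begin{theorem}\label{thm:main}
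Let $a\geq b\geq 5$ and $k\geq 2b-6$. Then $(a,b)$ is $(k,l)$-nonnegative if and only if $l\leq a$. In particular, Conjecture \ref{c1} is false for
$$w=[1,2,8,9,3,4,5,6,7,10]\in S_{10},\qquad \S_w=s_{(5,5)}(x_1,x_2,x_3,x_4).$$
\end{theorem}

Failure is in fact the typical behavior.

\begin{theorem}\label{thm:most}
Suppose that $\la_i-\la_{i+1}\geq5$ or $\la'_i-\la'_{i+1}\geq 5$ for some $i\geq2$. Then for all sufficiently large $k$ and $l$ the shape $\la$ is not $(k,l)$-nonnegative. The proportion of partitions of $N$ that satisfy this hypothesis tends to $1$ as $N\to\infty$.
\end{theorem}

On the other hand, the list of shapes in \cite{MPP} can be enlarged.

\begin{theorem}\label{thm:pos}
Let $\la$ be a hook, a hook plus a box at $(2,2)$, a shape $(a,3)$, or a shape $(2,2,2,1^c)$. Then $\la$ is $(k,l)$-nonnegative for all $k$ and $l$, and the coefficients can be taken to be integers.
\end{theorem}

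The first two families are those of \cite{MPP}; our argument gives a short new proof for them.

\subsection{Quantum cohomology}

The deformation $\E_n^q$ of $\E_n$ has central parameters $q_1,\dots,q_{n-1}$, and the relations $x_{i\,i+1}^2=0$ are replaced by $x_{i\,i+1}^2=q_i$. The quantum nonnegativity conjecture \cite[Conjecture 14.1]{FK} is the analogue of Conjecture \ref{c1} in $\E_n^q$ for the quantum Schubert polynomials $\S_w^q$ of \cite{FGP}. Setting all $q_i=0$ sends $\E_n^q$ onto $\E_n$ and $\S_w^q$ to $\S_w$, and preserves nonnegative expansions.

\begin{corollary}
The quantum nonnegativity conjecture is false. It fails for each of the counterexamples in Theorems \ref{thm:main} and \ref{thm:most}.
\end{corollary}

\section{The nonnegativity conjecture for $s_\la$ where $\la=(a,5)$}
\label{sec:five}

This section proves the basic case of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:five}
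For every $a\geq5$ we have $s_{(a,5)}(\t_1,\t_2,\t_3,\t_4)\notin\E^+_{a+5}$.
\end{theorem}

We first describe the action that we use, and then prove three lemmas.

Let $T$ be a set of $n$ {\it tokens} with a total order $\prec$. An {\it arrangement} is a bijection $z$ from the set of {\it positions} $\{1,\dots,n\}$ to $T$. For $i<j$, let $z\cdot x_{ij}$ be the result of swapping the tokens in positions $i$ and $j$ if $z(i)\prec z(j)$, and let it be $0$ otherwise. This defines a right action of $\E_n$ on the span of the arrangements. Up to reversing the order, it is the {\it extended Bruhat action} of Lee \cite[Section 3]{Lee}.

The relations are quickly checked. Let positions $i<j<k$ hold $\alpha,\beta,\gamma$. The monomials $x_{ij}x_{jk}$, $x_{ik}x_{ij}$ and $x_{jk}x_{ik}$ permute these tokens in the same way. The first is nonzero on the arrangement when $\alpha$ is the smallest of the three, the second when $\alpha\prec\gamma\prec\beta$, and the third when $\alpha\prec\beta\prec\gamma$. The other three-term relation is the same with $\gamma$ largest, and the remaining relations are clear.

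Each monomial of $h_d(\t)$ in Theorem \ref{th:pieri} is a product of factors $x_{ij_1}\cdots x_{ij_s}$ on disjoint sets of positions. Such a factor is nonzero on $z$ exactly when $z(i)\prec z(j_1)\prec\dots\prec z(j_s)$, and it then permutes these tokens cyclically. Hence an arrangement $z'$ occurs in $z\cdot\sum_d h_d(\t)$ if and only if
\begin{itemize}
\item[(P1)] $z'(j)\preceq z(j)$ for all $j\in J$, and
\item[(P2)] every cycle of $z^{-1}z'$ contains at most one element of $I$.
\end{itemize}
In this case $z'$ has coefficient $1$, it is determined by $z$ and $z'|_J$, and the degree $d$ is the number of $j\in J$ with $z'(j)\neq z(j)$. We call the passage from $z$ to $z'$ a {\it round}. This description is a form of the Pieri rules of \cite{sottile,FGX}.

\medskip

Now fix $a\geq 5$, and put $r=a-4$, $k=4$ and $n=a+5=r+9$. The tokens, in their {\it standard order} $<$, are
$$1<2<3<4<m_0<m_1<\dots<m_r<\bar4<\bar3<\bar2<\bar1.$$
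The following table names the positions from left to right and defines two arrangements $u$ and $v$. The first four positions form $I$, and $R$ is the last position.
$$
\begin{array}{c|cccc|cccccccc}
 & X&Y&Z&\bar Z& P&K_1&\cdots&K_r&\bar P&Q&\bar Q&R\\ \hline
u& 1&2&3&\bar4& m_0&m_1&\cdots&m_r&\bar1&4&\bar2&\bar3\\
v& \bar1&\bar2&4&\bar3& 1&m_0&\cdots&m_{r-1}&m_r&2&\bar4&3
\end{array}
$$
We keep $u$ and $v$ fixed and vary the order on the tokens. For a total order $\prec$ and $\xi\in\E_n$, let $\phi_\prec(\xi)$ be the coefficient of $v$ in $u\cdot\xi$. This linear functional takes the values $0$ and $1$ on monomials. By the Jacobi-Trudi identity,
$$\phi_\prec\big(s_{(a,5)}(\t)\big)=N_1-N_0,\qquad\text{where } N_c=\phi_\prec\big(h_{a+1-c}(\t)\,h_{4+c}(\t)\big).$$

A {\it chain} is a pair of rounds, from $u$ to some $z$ and from $z$ to $v$, with $a+5$ swaps in total. Along a chain, the token in a position of $I$ can only increase, and the token in a position of $J$ can only decrease. Every $j\in J$ has $u(j)\neq v(j)$, so it is used in one round or in both. We call it {\it single} or {\it double} accordingly. Since $|J|=a+1$, every chain has $4$ doubles and $r+1$ singles, and $N_c$ counts the chains with $c$ singles in the second round. Two observations force positions to be single.
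\begin{itemize}
\item[(A)] If $j\in J$ and no token lies between $v(j)$ and $u(j)$, then $j$ is single.
\item[(B)] Let $i\in I$, and suppose that $u(i)=v(j)$ is the smallest token and $v(i)=u(j')$ is the largest, where $j,j'\in J$. Then the first swap of $i$ is the last swap of $j$, and the last swap of $i$ is the first swap of $j'$. So $j$ and $j'$ are not both double: otherwise $i$ would make its first swap in the second round and its last swap in the first.
\end{itemize}

\begin{lemma}\label{lem:one}
For the standard order, $\phi_<\big(s_{(a,5)}(\t)\big)=1$.
\end{lemma}

\begin{proof}
By (A) and (B), the $r+1$ singles of a chain are $K_1,\dots,K_r$ and exactly one of $P,\bar P$. So $Q$, $\bar Q$ and $R$ are double, which forces $z(Q)=3$ and $z(\bar Q)=\bar3$. The tokens $z(K_s)\in\{m_{s-1},m_s\}$ are distinct, so they are all of $m_0,\dots,m_r$ except one, say $m_t$. Then $K_1,\dots,K_t$ are used in the first round and $K_{t+1},\dots,K_r$ in the second.

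Suppose that $P$ is double. By (B), the position $X$ passes from $1$ to $\bar1$ within the second round, where a swap with $j\in J$ replaces its token $v(j)$ by $z(j)$. It never holds $4$ or $\bar3$, since these are not in $v(J)$. Nor does it hold $\bar 4$, which would be replaced by $z(\bar Q)=\bar 3$. Its first new token is $z(P)\in\{2,4\}$, so $z(P)=2$. It then receives $z(Q)=3$, and then $z(R)\in\{4,m_t,\bar4\}$, so $z(R)=m_t$. Its last swap is with $\bar P$. Thus $z|_J$ is determined by $t$. Each $t\in\{0,\dots,r\}$ does give a chain:
\begin{center}
\begin{tabular}{lll}
first round: & $Y$ swaps with $P,K_1,\dots,K_t,R,\bar Q$; & $Z$ swaps with $Q$;\\
second round: & $X$ swaps with $P,Q,R,K_{t+1},\dots,K_r,\bar P$; & $\bar Z$ swaps with $\bar Q$.
\end{tabular}
\end{center}
This chain has $t$ singles in the first round and $r+1-t$ in the second.

The involution $c\leftrightarrow\bar c$, $m_s\leftrightarrow m_{r-s}$ reverses the standard order. It interchanges $u$ and $v$, up to a permutation of positions that preserves $I$ and $J$ and exchanges $P$ with $\bar P$. By (P1) and (P2), it sends chains to chains with the two rounds interchanged. So the chains in which $\bar P$ is double have $t$ singles in the second round, one chain for each $t\in\{0,\dots,r\}$. Since $r\geq 1$, we get $N_0=1$ and $N_1=2$.
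\end{proof}

We say that a list of tokens is {\it consecutive} if it is increasing and forms an interval of the order.

\begin{lemma}\label{lem:zero}
We have $\phi_\prec\big(s_{(a,5)}(\t)\big)=0$ for an order $\prec$ of any of the following types.
\begin{itemize}
\item[(a)] $v(i)\prec u(i)$ for some $i\in I$, or $u(j)\prec v(j)$ for some $j\in J$.
\item[(b)] The token $1$ is smallest, $\bar1$ is largest, $m_0,\dots,m_r$ are consecutive, and $v(j),u(j)$ are consecutive for some $j\in\{Q,\bar Q,R\}$.
\item[(c)] The tokens $1,m_0,\dots,m_r$ are consecutive, or $m_0,\dots,m_r,\bar1$ are consecutive.
\item[(d)] The order is
$2\prec\bar4\prec1\prec3\prec m_0\prec\dots\prec m_r\prec\bar3\prec\bar1\prec4\prec\bar2$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (a) there is clearly no chain. In case (b) a chain would have at least $r+2$ singles by (A) and (B), so again there is none.

In case (c), call the consecutive tokens $y_0\prec\dots\prec y_{r+1}$. For $1\leq s\leq r+1$ there is a position $j_s\in J$ with $u(j_s)=y_s$ and $v(j_s)=y_{s-1}$. By (A), these positions are exactly the singles of every chain. In $z$ they hold, in increasing order, all the $y_s$ except one token $y_t$, and $r+1-t$ of them are used in the second round. Let $p$ be the position with $z(p)=y_t$. Given another $t'\in\{0,\dots,r+1\}$, modify $z$ by putting $y_{t'}$ at $p$ and the other $y_s$ at $j_1,\dots,j_{r+1}$ in increasing order.

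The result is again a chain. Indeed, if $p\in J$, then $p$ is double, so $v(p)\prec y_t\prec u(p)$. Since $p$ is none of the $j_s$, this forces $v(p)\prec y_0$ and $y_{r+1}\prec u(p)$. So (P1) is preserved in both rounds. Condition (P2) is preserved because the cycles of $u^{-1}z$ and of $z^{-1}v$, with $j_1,\dots,j_{r+1}$ erased, do not change. Hence the number of chains with a given $t$ is independent of $t$, and $N_1=N_0$.

In case (d), apply (B) to $i=Y$. The first swap of $Y$ is the last swap of $Q$, its last swap is the first swap of $\bar Q$, and one of $Q,\bar Q$ is single. If $Q$ is single, then $Y$ holds $2,4,\bar2$ in turn. So $\bar Q$ receives $4$ and must exchange it for $\bar4$ in its one remaining swap. If $\bar Q$ is single, then $Y$ holds $2,\bar4,\bar2$ in turn. So $Q$ must have exchanged $4$ for $\bar4$ in its one earlier swap. In both cases some $i\in I\setminus\{Y\}$ passes from $\bar4$ to $4$, so that $u(i)\preceq\bar4$ and $4\preceq v(i)$. The first inequality forces $i=\bar Z$ and the second forces $i=Z$. So there is no chain.
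\end{proof}

The next lemma concerns arbitrary monomials, including those with factors $x_{ij}$ in which both indices lie in $I$ or both lie in $J$.

\begin{lemma}\label{lem:cover}
Let $\xi$ be a monomial of degree $n$ with $\phi_<(\xi)=1$. Then $\phi_\prec(\xi)=1$ for some order $\prec$ listed in Lemma \ref{lem:zero}.
\end{lemma}

\begin{proof}
Apply the factors of $\xi$ to $u$ one at a time. For each swap, of tokens $\alpha<\beta$, draw an edge $\alpha\to\beta$. This gives a directed multigraph $G$ on the tokens with $n$ edges. Call an order $\prec$ {\it compatible} if $\alpha\prec\beta$ for every edge $\alpha\to\beta$. A compatible order allows the same swaps, so it has $\phi_\prec(\xi)=1$. We assume that no order of type (a), (b) or (c) is compatible, and show that the order (d) is. Put
$$L=\{1,2,3,4\},\qquad M=\{m_0,\dots,m_r\},\qquad \bar L=\{\bar4,\bar3,\bar2,\bar1\}.$$

{\it First step: all edges but one.}
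If two tokens adjacent in the standard order are not joined by an edge, then transposing them gives a compatible order. As types (a) and (b) are excluded, $G$ contains the $r+4$ edges
\begin{equation}\label{edges}
2\to3,\quad 3\to4,\quad m_{s-1}\to m_s\ \ (1\leq s\leq r),\quad \bar4\to\bar3,\quad\bar3\to\bar2.
\end{equation}
Let $D\subseteq\{2,3,4\}$ consist of the tokens that can be reached from $1$ by a directed path. If no edge went from $D$ to $M$, then listing
$$\{2,3,4\}\setminus D,\quad 1,\quad M,\quad D,\quad \bar L,$$
each set in the standard order, would give a compatible order of type (c). The same reasoning applies to the tokens of $\{\bar4,\bar3,\bar2\}$ from which $\bar1$ can be reached. So $G$ has four more edges
$$1\to e,\qquad d\to m,\qquad m'\to d',\qquad e'\to\bar1,$$
where $m,m'\in M$, $2\leq e\leq d\leq4$ and $\bar4\leq d'\leq e'\leq\bar2$. We have found $r+8=n-1$ edges.

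{\it Second step: the last edge.}
The tokens held in turn by a position $p$ form a walk in $G$ from $u(p)$ to $v(p)$. These walks together traverse each edge exactly once upward and once downward, both at the time of the corresponding swap.

The walks of $X$ and $Y$ go from $L$ to $\bar L$. Among the edges found so far, only one leaves $L$ and only one enters $\bar L$. So the last edge is $g\to g'$ with $g\in L$ and $g'\in\bar L$. Moreover, no walk other than those of $X$ and $Y$ ever leaves $L$ or enters $\bar L$.

It follows that $Z$ and $Q$ stay in $L$, and that $\bar Z$ and $\bar Q$ stay in $\bar L$. The graph $G$ induces a tree on each of these sets. Therefore:
\begin{itemize}
\item $Z$ traverses $3\to4$ upward, and $Q$ traverses $3\to4$ and $2\to3$ downward;
\item $\bar Z$ traverses $\bar4\to\bar3$ upward, and $\bar Q$ traverses $\bar3\to\bar2$ and $\bar4\to\bar3$ downward.
\end{itemize}
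These six traversals are unavailable to the other positions.

The walk of $P$ goes from $M$ to $L$ and cannot enter $\bar L$, so it descends along $d\to m$. Hence $R$, which goes from $\bar3$ to $3$, enters $L$ along $g\to g'$. Since $R$ is the last position, its walk only descends. It can descend neither from $\bar3$ to $\bar4$ nor from $4$ to $3$. So the last edge is $3\to\bar3$.

{\it Third step: the tokens $d,e,d',e'$.}
The position $P$ walks inside $L$ from $d$ to $1$. It passes through $e\leq d$ and cannot descend along $3\to4$ or $2\to3$. So $e=d$. Likewise $\bar P$ leaves $\bar L$ along $m'\to d'$, after walking inside $\bar L$ from $\bar1$ through $e'$ to $d'$. So $e'=d'$.

Suppose that $d=4$. The walk of $P$ shows that the swap $4\to m$ precedes the swap $1\to4$. The position, $X$ or $Y$, that ascends $4\to m$ must have arrived at $4$ earlier, hence along $3\to4$. But this traversal belongs to $Z$. Similarly, if $d'=\bar4$, then the walk of $\bar P$ shows that the swap $\bar4\to\bar1$ precedes $m'\to\bar4$. The position that ascends $m'\to\bar4$ must then continue along $\bar4\to\bar3$, which belongs to $\bar Z$. So $d\neq4$ and $d'\neq\bar4$.

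If $d=2$, the first of the following two orders is compatible, and if $d'=\bar2$, the second is:
$$1,\,2,\,m_0,\dots,m_r,\,\bar4,\,3,\,\bar3,\,4,\,\bar2,\,\bar1;\qquad\quad
1,\,2,\,\bar4,\,3,\,\bar3,\,4,\,m_0,\dots,m_r,\,\bar2,\,\bar1.$$
Both are of type (b), with $j=R$. Hence $d=e=3$ and $d'=e'=\bar3$. The edges of $G$ are now \eqref{edges} together with
$$1\to3,\qquad 3\to m,\qquad 3\to\bar3,\qquad m'\to\bar3,\qquad\bar3\to\bar1,$$
and the order (d) is compatible with all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Suppose that $s_{(a,5)}(\t)=\sum c_\xi\,\xi$, a sum over monomials with all $c_\xi\geq0$. Since $\E_n$ is graded, we may assume that every $\xi$ has degree $a+5=n$. By Lemma \ref{lem:one}, some $\xi$ has $c_\xi>0$ and $\phi_<(\xi)=1$. For the order $\prec$ given by Lemma \ref{lem:cover} we get $\phi_\prec(s_{(a,5)}(\t))\geq c_\xi>0$. This contradicts Lemma \ref{lem:zero}.
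\end{proof}

\section{Failure of the nonnegativity conjecture for other shapes $\la$}
\label{sec:other}

For $B\subseteq\{1,\dots,n\}$, let $\E_B$ be the Fomin-Kirillov algebra on the ordered set $B$, and let $\t^B$ be the list of its Dunkl elements indexed by $I\cap B$. Let $B'$ be the complement of $B$. Sending to zero every generator with one index in $B$ and one in $B'$ defines a homomorphism $\E_n\to\E_B\otimes\E_{B'}$, under which
\begin{equation}\label{coprod}
s_\la(\t)\longmapsto\sum_\nu s_{\la/\nu}(\t^B)\otimes s_\nu(\t^{B'}).
\end{equation}

\begin{lemma}\label{lem:restrict}
\begin{itemize}
\item[(i)] If $\la$ is $(k,l)$-nonnegative, then it is $(k_0,l_0)$-nonnegative for all $k_0\leq k$ and $l_0\leq l$, and $\la'$ is $(l,k)$-nonnegative.
\item[(ii)] If $\la$ is $(k+1,l+\la_1)$-nonnegative, then $\la^{\rm r}$ is $(k,l)$-nonnegative.
\item[(iii)] If $\la$ is $(k+\la'_1,l+1)$-nonnegative, then $\la^{\rm c}$ is $(k,l)$-nonnegative.
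\end{itemize}
\end{lemma}

\begin{proof}
For the first claim of (i), choose $B$ with $k_0$ elements of $I$ and $l_0$ elements of $J$, and send all generators with an index outside $B$ to zero. For the second, use the automorphism $x_{ij}\mapsto x_{n+1-j\;n+1-i}$. It preserves $\E_n^+$, and by Theorem \ref{th:pieri} it sends $h_d(\t_1,\dots,\t_k)$ to $e_d(\t_1,\dots,\t_l)$.

For (ii), put $p=\la_1$ and work in $\E_{k+1+l+p}$. Let $B'$ consist of one of the first $k+1$ positions and $p$ of the others. Take a matrix entry of the extended Bruhat action of $\E_{B'}$ in which $h_p(\t^{B'})$ equals $1$. Let $\psi$ be the functional given by this entry in degree $p$ and by zero in all other degrees. It is nonnegative on monomials. Since $\t^{B'}$ is a single variable, $\psi(s_\nu(\t^{B'}))$ is $1$ for $\nu=(p)$ and $0$ otherwise. Applying $1\otimes\psi$ to \eqref{coprod} gives $s_{\la/(p)}(\t^B)\in\E_B^+$, and $s_{\la/(p)}=s_{\la^{\rm r}}$.

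Part (iii) follows from (ii) by conjugation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $l<a$ then $s_{(a,b)}(\t)=0$. If $l=a$ then $s_{(a,b)}(\t)=h_a(\t)h_b(\t)$ by \eqref{peel}. Now suppose that $(a,b)$ is $(k,l)$-nonnegative with $l>a$. Delete $b-5$ columns using Lemma \ref{lem:restrict}(iii), and then apply (i). Since $k-2(b-5)\geq4$, the shape $(a-b+5,5)$ is $(4,a-b+6)$-nonnegative. This contradicts Theorem \ref{thm:five}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:most}]
By conjugation we may assume that $\la_i-\la_{i+1}\geq5$. Deleting the first $i-2$ rows and then the first $\la_{i+1}$ columns leaves the two-row shape $(\la_{i-1}-\la_{i+1},\,\la_i-\la_{i+1})$. So the first claim follows from Lemma \ref{lem:restrict} and Theorem \ref{thm:main}.

Deleting five columns of height two is a bijection from the partitions of $N$ with $\la_2-\la_3\geq5$ to the partitions of $N-10$. The second claim follows because the partition function satisfies $p(N-10)/p(N)\to1$, by the Hardy-Ramanujan asymptotic formula.
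\end{proof}

\section{The nonnegativity conjecture for $s_\la$ where $\la=(a,3)$}
\label{sec:three}

A monomial defines a multigraph on $\{1,\dots,n\}$, with an edge $ij$ for each factor $x_{ij}$. The relations of $\E_n$ preserve the set partition into connected components, so $\E_n$ is a direct sum of pieces indexed by set partitions; see \cite[Section 2]{Liu}. We write $[\xi]$ for the {\it connected part} of $\xi\in\E_n$, obtained by keeping the monomials whose graph is connected. The next proposition treats the one connected part that \eqref{peel} will not reach.

A {\it filling} $F$ assigns to each $i\in I$ and each round $c\in\{1,2\}$ a sequence $F_{i,c}$ of elements of $J$, so that no element occurs twice in the same round. Put
$$x_c^F=\prod_{i\in I}\ \prod_{j\in F_{i,c}}x_{ij},\qquad x^F=x_1^Fx_2^F,$$
where the inner product follows the order of the sequence. By Theorem \ref{th:pieri}, $h_d(\t)h_e(\t)$ is the sum of $x^F$ over the fillings of {\it size} $(d,e)$, those with $d$ entries in round $1$ and $e$ entries in round $2$. We call $F$ {\it connected} if the graph of $x^F$ is connected. The {\it support} of $F$ is the set of its entries, and an entry is {\it single} if it occurs in only one round.

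Draw an arrow $j\to j'$ if $j'$ comes after $j$ in some $F_{i,1}$, or before $j$ in some $F_{i,2}$. A single is {\it terminal} if no other single can be reached from it along arrows. Let $\tau(F)$ be the number of terminal singles.

\begin{proposition}\label{prop:tree}
Let $a\geq b\geq1$, $k=b$ and $l=a+1$. Then
\begin{equation}\label{tree}
\big[s_{(a,b)}(\t)\big]=\sum_{F\in\mathcal A}x^F+\sum_{F\in\mathcal B}\big(\tau(F)-1\big)\,x^F.
\end{equation}
Here $\mathcal A$ is the set of connected fillings of size $(a,b)$ whose unique single in round $2$ is not terminal, and $\mathcal B$ is the set of connected fillings of size $(a+1,b-1)$. Moreover, $\tau(F)\geq1$ for all $F\in\mathcal B$.
\end{proposition}

\begin{proof}
Call a filling {\it prime} if it has exactly one single, and its whole support can be reached from that single. For fillings $E$ and $C$ with disjoint supports, define $E\circ C$ by the concatenations $E_{i,1}C_{i,1}$ in round $1$ and $C_{i,2}E_{i,2}$ in round $2$. The commutation relations give
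\begin{equation}\label{glue}
x^{E\circ C}=x_1^E\,x^C\,x_2^E.
\end{equation}
No arrow of $E\circ C$ leaves the support of $C$. So if $C$ is prime, its single is terminal in $E\circ C$. Conversely, let $j$ be a terminal single of $F$. The entries that can be reached from $j$ form a final segment of each $F_{i,1}$ and an initial segment of each $F_{i,2}$. So $F=E\circ C$ in a unique way with $C$ prime and $j$ its single.

For a nonempty $S\subseteq J$, let $\pi_c(S)$ be the sum of $x^C$ over the prime fillings with support $S$ whose single is in round $c$. We claim that
\begin{equation}\label{prime}
\pi_1(S)=\pi_2(S).
\end{equation}
Put $s=|S|$. The evaluations of $h_sh_{s-1}$ and $h_{s-1}h_s$ at $\t^{I\cup S}$ are equal. They are the sums of $x^F$ over the fillings with support $S$ and exactly one single, lying in round $1$ and in round $2$ respectively. That single is terminal, so \eqref{glue} gives
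$$\sum_{\emptyset\neq S'\subseteq S}\ \sum_E x_1^E\,\big(\pi_1(S')-\pi_2(S')\big)\,x_2^E=0,$$
where $E$ runs over the fillings with support $S\setminus S'$ and no singles. Now \eqref{prime} follows by induction on $s$.

Multiply \eqref{prime} by $x_1^E$ on the left and by $x_2^E$ on the right. Sum over all $S$ and all fillings $E$ with support $J\setminus S$ and no single in round $2$, and take the connected part in degree $a+b$. The left side becomes $\sum_{F\in\mathcal B}\tau(F)x^F$. A connected filling of size $(a,b)$ has support $J$, so it has exactly one single in round $2$. The right side becomes the sum over those in which this single is terminal. Thus
$$\sum_{F\in\mathcal B}\tau(F)\,x^F=\big[h_a(\t)h_b(\t)\big]-\sum_{F\in\mathcal A}x^F.$$
Since $s_{(a,b)}=h_ah_b-h_{a+1}h_{b-1}$, this proves \eqref{tree}.

Finally, let $F\in\mathcal B$. It has a single, because $b-1<a+1$. So it is enough to show that its arrows contain no directed cycle. The graph of $x^F$ is connected with $a+b=n-1$ edges, so it is a tree. Each arrow $j\to j'$ comes from a path $j,i,j'$ in this tree, so a shortest directed cycle gives a closed walk. A closed walk in a tree backtracks somewhere. Hence two successive arrows $j\to j'\to j''$ come from the same $i$. The edge $ij'$ occurs only once, so both arrows come from the same sequence $F_{i,c}$. Then $j\neq j''$ and there is an arrow $j\to j''$, which gives a shorter cycle, a contradiction.
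\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
In this proof, nonnegative means a nonnegative integer combination of monomials. The automorphism in the proof of Lemma \ref{lem:restrict}(i) reduces the shapes $(2,2,2,1^c)$ to the shapes $(a,3)$. The other three families, together with the empty shape, are closed under passing to subdiagrams. We argue by induction on $|\la|$, for all $k$ and $l$ at once.

We first show that $[s_\la(\t)]$ is nonnegative. It is zero unless $\la$ fits in the $k\times l$ rectangle and $k+l\leq|\la|+1$, since a connected graph on $n$ vertices has at least $n-1$ edges. If $\la_1=l$ or $\la'_1=k$, we use \eqref{peel}, Theorem \ref{th:pieri} and the induction hypothesis. Otherwise
$$\la_1+\la'_1+2\leq k+l\leq|\la|+1.$$
This is impossible for a hook or a hook plus a box. For $\la=(a,3)$ it forces $k=3$ and $l=a+1$, and Proposition \ref{prop:tree} applies.

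Now let $B_1,\dots,B_p$ be the blocks of any set partition. Iterating \eqref{coprod}, the corresponding component of $s_\la(\t)$ is
$$\sum_{\nu^1,\dots,\nu^p}c^{\la}_{\nu^1\cdots\nu^p}\,\big[s_{\nu^1}(\t^{B_1})\big]\cdots\big[s_{\nu^p}(\t^{B_p})\big].$$
Here $c^{\la}_{\nu^1\cdots\nu^p}\geq0$ is the coefficient of $s_\la$ in $s_{\nu^1}\cdots s_{\nu^p}$, and each connected part is taken on its own block. Only shapes $\nu^t\subseteq\la$ occur, so every factor is nonnegative. Summing over all set partitions completes the proof.
\end{proof}

\begin{corollary}\label{cor:seven}
Conjecture \ref{c1} holds for all Grassmannian permutations in $S_n$ with $n\leq7$.
\end{corollary}

\begin{proof}
Repeated use of \eqref{peel} reduces to a shape inside the $(k-1)\times(l-1)$ rectangle. Its side lengths add up to at most $5$, so Theorem \ref{thm:pos} applies.
\end{proof}

\section{Final remarks}

A two-row shape $(a,b)$ is $(k,l)$-nonnegative for all $k,l$ when $b\leq3$, and is not when $b\geq5$. We have not settled $b=4$. The argument of Section \ref{sec:three} reduces this family to the connected parts with $k=3$ and $l\in\{a+1,a+2\}$. By Corollary \ref{cor:seven}, the least $n$ with a Grassmannian counterexample is $8$, $9$ or $10$. We have proved Theorem \ref{thm:pos} only in $\E_n$, and not in $\E_n^q$.

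Two consequences of Conjecture \ref{c1} are not refuted by our example. Lee \cite{Lee} observed that the conjecture implies that all matrix entries of $\S_w(\t_1,\dots,\t_n)$ in the extended Bruhat action are nonnegative. These entries are tied to Chern-Schwartz-MacPherson classes of Schubert cells; see also \cite{FGX}. The entries of $s_{(a,5)}(\t)$ computed here are all $0$ or $1$. One may also still ask for a nonnegative combination of monomials that agrees with $\S_w(\t_1,\dots,\t_n)$ only as an operator on $\H^*(\Fl_n)$. Theorem \ref{thm:five} shows that in general such a formula cannot follow from the relations of $\E_n$, and its proof shows that it cannot hold in the extended Bruhat action.

\begin{thebibliography}{MPP}

\bibitem[FGX]{FGX} N.~J.~Y. Fan, P.~L. Guo and R. Xiong, Pieri and Murnaghan-Nakayama type rules for Chern classes of Schubert cells, arXiv:2211.06802.

\bibitem[FGP]{FGP} S. Fomin, S. Gelfand and A. Postnikov, Quantum Schubert polynomials, {\it J. Amer. Math. Soc.} {\bf 10} (1997), 565--596.

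\bibitem[FK]{FK} S. Fomin and A.~N. Kirillov, Quadratic algebras, Dunkl elements, and Schubert calculus, in {\it Advances in Geometry}, Progr. Math. {\bf 172}, Birkh\"auser, 1999, 147--182.

\bibitem[Lee]{Lee} S.~J. Lee, Chern class of Schubert cells in the flag manifold and related algebras, arXiv:1604.04523.

\bibitem[Liu]{Liu} R.~I. Liu, On the commutative quotient of Fomin-Kirillov algebras, arXiv:1409.4872.

\bibitem[MPP]{MPP} K. M\'esz\'aros, G. Panova and A. Postnikov, Schur times Schubert via the Fomin-Kirillov algebra, {\it Electron. J. Combin.} {\bf 21} (2014), no.~1, Paper 1.39.

\bibitem[P]{P} A. Postnikov, On a quantum version of Pieri's formula, in {\it Advances in Geometry}, Progr. Math. {\bf 172}, Birkh\"auser, 1999, 371--383.

\bibitem[S]{sottile} F. Sottile, Pieri's formula for flag manifolds and Schubert polynomials, {\it Ann. Inst. Fourier} {\bf 46} (1996), 89--110.

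\bibitem[Yu]{Yu} T. Yu, Two-row Schur times Schubert via parallel classes of positroid varieties, arXiv:2611.07351.

\end{thebibliography}

\end{document}
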